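# Special Lagrangian cones with links of prescribed stable topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected oriented manifold of dimension $n\ge3$. Using a gluing construction, we prove that $M\#k(S^1\times S^{n-1})$ is the link of a regular special Lagrangian cone in $\mathbb C^{n+1}$ for all large $k$ if and only if the complexified tangent bundle of $M$ is trivial.

## 1. Introduction

Special Lagrangian submanifolds were introduced by Harvey and Lawson [7], and their singularities are central to the Strominger–Yau–Zaslow picture of mirror symmetry [24]. Joyce's theory of isolated conical singularities [16] takes as its input a *regular* special Lagrangian cone. This is the cone over a closed embedded special Legendrian submanifold of $\mathbb S^{2n+1}$, called its link. A basic question is which manifolds occur as links.

For $n=2$, links of genus one come from symmetry and integrable systems [2, 8, 15]. Haskins and Kapouleas [9] constructed immersed links of every odd genus by gluing. Heller, Ouyang and Pedit [13] recently constructed embedded links of genus $\frac12(k-1)(k-2)$ for all large $k$. In higher dimensions the known constructions include equivariant ones [7, 15], twisted products [3, 11, 20], and the gluing of symmetric building blocks [10]. None of these starts from an arbitrary prescribed manifold.

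There is one evident restriction: a link has trivial complexified tangent bundle. See Haskins and Pacini [12] for the role of this condition in the corresponding soft problems. We prove that, up to adding handles, it is the only restriction.

**Theorem A.** *Let $M$ be a closed connected oriented smooth manifold of dimension $n\ge3$. The following are equivalent.*

1. *$TM\otimes\mathbb C$ is trivial.*
2. *For some $k\ge0$, $M\#k(S^1\times S^{n-1})$ is diffeomorphic to the link of a regular special Lagrangian cone in $\mathbb C^{n+1}$.*
3. *The same holds for every sufficiently large $k$.*

**Corollary B.** *Statement (3) holds for every closed orientable $3$-manifold and for every homotopy sphere of dimension at least three. It holds for a closed oriented $4$-manifold exactly when the signature vanishes. If $n\ge4$ and $G$ is finitely presented, then for all large $k$ the free product $G*F_k$ is the fundamental group of the link of a regular special Lagrangian cone in $\mathbb C^{n+1}$.*

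We do not decide whether one can take $k=0$. Our necks carry nonzero flux and therefore cannot separate, so the method always produces handles.

We now describe the construction informally. The topology of $M$ is carried by a *model*: a complete special Lagrangian in $\mathbb C^n$ with planar ends, diffeomorphic to $M$ minus finitely many points. We start from a Legendrian immersion supplied by Gromov's $h$-principle. Attaching many planes through small Lawlor necks [18] changes its phase by a definite amount, independent of its geometry. Finitely many repetitions make the phase zero. Removing an obstruction by many connected sums is an idea of Taubes [25], and the estimate we use reflects the screening effect of Cioranescu and Murat [4].

We would like to shrink the model and close each end with a great sphere. These spheres are not in equilibrium, so something must hold them. For this we build a finite framework of great spheres which intersect modulo a circle action. The framework is rigid and carries a positive stress, in a sense borrowed from tensegrity theory [23]. We take its orbit under the subgroup $\mathbb Z_m$ of the circle and join the spheres by Lawlor necks, as in [1, 16, 19, 22]. The balancing formula deals with the approximate kernel, as in [9, 17].

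Two further points are essential. First, the stress can be varied so that the configuration closes up to accuracy $o(1/m)$ with the spheres in prescribed positions. This is finer than the spacing $1/m$ of the sheets, and it gives embeddedness. Second, each intersection of two great spheres provides two antipodal necks, which we attach to different members of the orbit. The resulting structure loses only a very small power of $m$ in stiffness. It can therefore absorb a *single* copy of the model, although this breaks the symmetry.

Section 2 recalls the basic geometry. Sections 3 and 4 construct the models and the framework. Section 5 defines the initial submanifolds, and Section 6 treats the linearized equation. The main results are proved in Section 7. Appendix A describes the perturbation of Legendrian immersions.

### Notation and conventions

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ when both inequalities hold. Given a scale function $\rho$, the quantity $|f|_{j,x}$ is the $C^{j,1/2}$ norm of $f$ on the ball of radius $c\rho(x)$ about $x$, computed in the metric $\rho(x)^{-2}g$. We put
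$$[u](x)=\rho(x)^{-2}\,|u-u(x)|_{2,x}.$$
Estimates for explicitly constructed functions hold for all scaled derivatives. By elliptic regularity, so do the estimates for the solutions we obtain.

## 2. Special Lagrangian cones and special Legendrian submanifolds

### The phase and the balancing formula

On $\mathbb S^{2n+1}$ we use the contact form $\alpha=\frac12\sum(x_jdy_j-y_jdx_j)$. Let $\Omega=dz_0\wedge\dots\wedge dz_n$, and let $Z$ be the Euler field. The phase $\theta$ of an oriented Legendrian immersion is defined by $\iota_Z\Omega=e^{i\theta}\mathrm{vol}$. The immersion is *special* if $\theta=0$. The Hamiltonian of a Legendrian variation is $\alpha$ applied to its velocity. A normal variation with Hamiltonian $u$ changes $\theta$ by
$$\mathcal Lu=\Delta u+2(n+1)u.$$

Let $\mathfrak g$ be the space of traceless Hermitian forms $h(z)=\langle Az,z\rangle$. Such a form is the Hamiltonian of the field $X=2iAz$ in $\mathfrak{su}(n+1)$. Put $\beta_h=\frac1{2(n+1)}\operatorname{Re}(\iota_X\iota_Z\Omega)$. Cartan's formula gives $d\beta_h=-\frac12\operatorname{Re}\iota_X\Omega$. Hence every compact Legendrian domain $D$ satisfies
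$$\int_{\partial D}\beta_h=\int_Dh\sin\theta .\tag{2.1}$$

By a *sphere* we mean the unit sphere of a special Lagrangian subspace of $\mathbb C^{n+1}$. Spheres form a compact connected manifold $\mathcal S$. The kernel of $\mathcal L$ on a sphere $S$ is the space $\mathfrak q(S)=T_S\mathcal S$ of traceless quadratic forms on its span.

### The flat limit and Lawlor necks

Let $\mathbb H=\mathbb C^n\times\mathbb R$, with coordinates $(\zeta,s)$ and contact form $ds+\lambda$, where $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$. We call $s$ the height. Dilation by $\delta$ is the map $(\zeta,s)\mapsto(\delta\zeta,\delta^2s)$. A Legendrian in $\mathbb H$ takes its metric and phase from its projection to $(\mathbb C^n,\Omega_0)$, where $\Omega_0=d\zeta_1\wedge\dots\wedge d\zeta_n$. Here $\mathcal L=\Delta$.

An end is *planar* if it is the $1$-jet graph, over an exterior domain in an affine Legendrian plane, of a function $f$ with
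$$|\nabla^jf|=O(|x|^{2-n-j})\qquad(j\ge0).\tag{2.2}$$

An ordered pair $(P,P')$ of special Lagrangian planes is a *Lawlor pair* if $P'=\operatorname{diag}(e^{-i\phi_j})P$ in some orthonormal basis of $P$, with $\phi_j>0$ and $\sum\phi_j=\pi$. This is an open condition on pairs of special planes. We use the following consequences of Lawlor's explicit formulas [18, 14].

For each Lawlor pair and each $\eta>0$ there is an embedded special Lagrangian $S^{n-1}\times\mathbb R\subset\mathbb C^n$ whose lift to $\mathbb H$ has planar ends on $P\times\{0\}$ and $P'\times\{\eta\}$. It depends smoothly on the pair, and by dilation on $\eta$. For $\eta=1$ and $\rho=1+|\zeta|$,
$$\min(s,1-s)\approx\rho|\nabla s|\approx\rho^{2-n}.\tag{2.3}$$

The *flux* of the neck is the integral of $\operatorname{Im}\Omega_0$ over a chain bounded by its waist, the waist being oriented as the boundary of the first end. A variation $u$ changes the flux by $\int_{\rm waist}\partial_\nu u$. Dilation has Hamiltonian $2s$, so $s$ is harmonic and the flux is $\kappa\eta^{n/2}$ with $\kappa=\kappa(P,P')>0$. The bounded harmonic function with limits $a,a'$ at the two ends satisfies
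$$\int_{\rm waist}\partial_\nu u=\tfrac n2\kappa\eta^{n/2-1}(a'-a).\tag{2.4}$$

When all $\phi_j=\pi/n$, the neck is the *catenoid* $\{zx:x\in S^{n-1},\ \operatorname{Im}z^n=\text{const}\}$, with $z$ on one branch of the curve. Let $\Gamma$ be the fundamental solution of $\Delta$ on $\mathbb R^n$. For every $c\ne0$, of either sign, some catenoid has an end over $\mathbb R^n$ with graph function $c\,\Gamma+O(|c|^3|x|^{2-3n})$.

## 3. The models with planar ends

**Definition 3.1.** A *model* is a connected special Legendrian immersion $N\to\mathbb H$ which outside a compact set consists of a positive finite number of planar ends. Adding a point to each end, with the chart given by inversion, produces a closed manifold $\widehat N$.

**Lemma 3.2.** *A model with asymptotic planes $\Pi=(\Pi_i)$ lies in a smooth family of models $N(\Pi')$, where $\Pi'$ ranges over all nearby tuples of affine special Legendrian planes.*

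*Proof.* Move the ends rigidly, cutting off the Hamiltonians of the motions. This creates a small compactly supported phase. The Laplacian is an isomorphism from the weighted Hölder space of decay $|\zeta|^{-1/2}$ to that of decay $|\zeta|^{-5/2}$, so the implicit function theorem removes this phase. On an end the equation reads $\Delta f=O(|\nabla^2f|^3)$, and any power decay improves to (2.2). ∎

**Proposition 3.3.** *If $TM\otimes\mathbb C$ is trivial, there is an embedded model $N\subset\mathbb H$ with $\widehat N\cong M$ whose asymptotic planes are pairwise disjoint and have pairwise transverse projections.*

### Changing the phase

Call a connected Legendrian immersion with real-valued phase *flat at infinity* if, outside a compact set, it consists of finitely many exterior domains in planes, on which $\theta=0$. Closed immersions are allowed.

**Lemma 3.4.** *There is $\varphi=\varphi(n)>0$ with the following property. Let $L$ be flat at infinity, and let $\theta'$ be a smooth compactly supported function with $|\theta'-\theta|\le\varphi$. Then there is a Legendrian immersion $L'$ with planar ends and $\widehat{L'}\cong\widehat L$, whose phase is constant on each end and bounded in absolute value by $\sup|\theta'|$.*

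*Proof.* After a dilation, there is a compact $U\subset L$ such that $L\setminus U$ consists of exteriors of unit balls in planes. We arrange that $L$ is flat and $\theta=\theta'=0$ near the closure of $L\setminus U$. Put $e=\theta'-\theta$.

We choose $R$ large and then $\varphi$ small, both depending only on $n$. Finally we let $d\to0$, and we put $r=\varphi^{1/n}d$. Implicit constants depend only on $n$, while $C_R$ may also depend on $R$. The curvature of $L$ and the variation of $\theta$ and $\theta'$ contribute only errors $o(1)$ as $d\to0$.

*Step 1: the approximate solution.* Take a maximal $d$-separated set $\{x_j\}\subset U$, and let $m_j\approx d^n$ be the volumes of its Voronoi cells in $U$. Within $d/R^2$ of each $x_j$ choose two points at distance $d/R^2$ from each other. Give them the charges $m_j(\pm2\varphi-e(x_j)/2)$. Enumerate all these points and charges as $y_k$ and $c_k$, so that $|c_k|\approx r^n$.

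Let $\psi$ be a radial bump function of integral one, obtained by rescaling a fixed function and supported in $Rd/2\le|x|\le Rd$. Let $G$ be the radial function supported in $|x|\le Rd$ with $\Delta G=\delta_0-\psi$. Using distances on $L$, put $v=\sum c_kG(\cdot-y_k)$.

The function $-\sum c_k\psi(\cdot-y_k)$ is a Riemann sum for $e*\psi$, plus $O(\varphi R^{-3})$ coming from the separation of the pairs. It therefore differs from $e$ by $O(\varphi/R)$ near $\operatorname{supp}e$, and by $O(\varphi R^{-3})$ elsewhere. It vanishes at distance more than $2Rd$ from $U$.

Let $f_k$ be the graph function of the catenoid with coefficient $c_k$ over $T_{y_k}L$. Add to $v$ the functions $f_k-c_k\Gamma$, cut off at distance $d/(10R^2)$ from $y_k$. Then, near $y_k$,
$$v=f_k+w_k,\qquad|\nabla^iw_k|\le C_R\,\varphi\,d^{2-i}.$$
Fix $T=T(n)$ so that the catenoids are graphs of small slope for $|x|\ge Tr$. Define $L''$ to be the graph $L_v$ of Appendix A outside the balls $B(y_k,2Tr)$; we call this the *main part*. Inside radius $Tr$ use the catenoid, including its second end, rotated by $e^{ie(y_k)/n}$. Between the two radii interpolate the graph functions. Denote by $Z_k$ the piece attached to the main part at $y_k$. Clearly $\widehat{L''}\cong\widehat L$.

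Let $\tilde\theta$ equal $\theta'$ on the main part and $\theta'(y_k)$ on the rotated catenoids, interpolated between. Put $\rho=\operatorname{dist}(\cdot,\{y_k\})$ on the main part and $\rho=r+|\zeta-\zeta(y_k)|$ on $Z_k$. The geometry of $L''$ is uniformly bounded at scale $\rho$. Define
$$\sigma=(r/\rho)^{2n}+\varphi\min(1,d/\rho)^{2+1/n},$$
omitting the second term on the pieces $Z_k$, and put $\|f\|_\sigma=\sup\sigma^{-1}|f|_{0,x}$.

Apart from the Riemann sum, there are two contributions to $\theta_{L''}-\tilde\theta$. The nonlinear terms and the cutoff of $f_k-c_k\Gamma$ give $C_R\varphi((r/\rho)^n+\varphi)$, supported in the main part where $\rho\lesssim Rd$. The interpolation gives $C_R\varphi d^2/r^2=C_R\varphi^{1-2/n}$, supported where $\sigma\approx1$. Thus
$$\|\theta_{L''}-\tilde\theta\|_\sigma\lesssim R^{-2/3}+C_R\varphi^{1/3}+o(1).\tag{3.1}$$

*Step 2: the supremum estimate.* Let $\|f\|_\sigma\le1$, and let $u$ be the solution of $\Delta u=f$ on $L''$ tending to zero at infinity. We claim that $\bar u=\sup|u|\lesssim r^2$. We may assume that $\bar u=\sup u$ and that $\bar u/r^2$ is large.

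Extend $Z_k$ out to radius $4Tr$. After dilation by $1/r$, this region lies in a compact family of manifolds with boundary and one Euclidean end. Comparison with the decaying harmonic function equal to $1$ on the boundary gives
$$u\le(1-c)\bar u,\qquad|u|\lesssim(\bar u+r^2)(r/\rho)^{n-2}\qquad\text{on }Z_k.\tag{3.2}$$
The second bound does not require $\bar u/r^2$ to be large.

Let $x$ lie in the main part within distance $d$ of $U$, and let $y_k$ be the nearest charge. Extend the metric over the removed balls, keeping it uniformly equivalent to that of $L$. Let $G_B$ be the positive Dirichlet Green's function of $B(x,10d)$. By [21], $G_B(y,z)\lesssim|y-z|^{2-n}$, and the reverse inequality holds on $B(x,5d)$. For small $c'$, the function
$$\bar u-c'\bar u\,r^{n-2}G_B(\cdot,y_k)+\int G_B(\cdot,y)\,\sigma(y)\,dy,$$
with the integral over the main part, dominates $u$ on the outer boundary. By (3.2) it also does so on the boundaries of the removed balls. Hence it dominates $u$ at $x$. There the last term is $\lesssim r^2(r/\rho)^{n-2}+\varphi d^2\lesssim r^2(r/\rho)^{n-2}$. It follows that
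$$u(x)\le\bar u-c\,\bar u\,(r/d)^{n-2}.\tag{3.3}$$

On the remaining region put $t=\operatorname{dist}(\cdot,U)\ge d$. Take the function $2-(d/t)^{1/n}$ for $t\le1/(2n)$, and continue it by a multiple of $|x|^{-1/n}$. Its corner is concave. Multiplied by $C\varphi d^2$, it is a supersolution of $\Delta w=-\sigma$. So on this region $u$ exceeds the right side of (3.3) by at most $C\varphi d^2$. Altogether $\bar u\,(r/d)^{n-2}\lesssim\varphi d^2=r^2(r/d)^{n-2}$, which proves the claim.

*Step 3: the derivative estimate.* We claim that $[u]\lesssim\sigma^{1/2}$. On $Z_k$ this follows from (3.2) and the Schauder estimates.

On the main part these estimates first give $[u]\lesssim r^2/\rho^2+\sigma\lesssim1$. The metrics of $L''$ and $L$ differ there by $O(\sigma)$ in scaled norms. Cutting $u$ off where $\rho\approx r$ therefore gives a function on $L$ whose Laplacian is $O(\sigma)$. Put $\ell=r\varphi^{-1/2}$. The interior gradient estimate on a ball of radius $\ell$ in $L$ gives
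$$|\nabla u|(x)\lesssim\frac{r^2}{\ell}+\int_{B(x,\ell)}\frac{\sigma(y)\,dy}{|x-y|^{n-1}}\lesssim\varphi^{1/2}r+r^n\rho^{1-n}.$$
Thus $[u]\lesssim\varphi^{1/2}r/\rho+(r/\rho)^n+\sigma$. Use this bound for $\rho\le\ell$ and the first bound for $\rho\ge\ell$. Since $r/d\le(d/\ell)^{1/(2n)}$, each is $\lesssim\sigma^{1/2}$ in its range.

*Step 4: the nonlinear equation.* By Step 3 and (A.1), the map
$$f\mapsto\tilde\theta-\theta_{L''}-Q(\Delta^{-1}f)$$
has Lipschitz constant $\lesssim\epsilon$ on the ball $\|f\|_\sigma\le\epsilon$. By (3.1) it has a small fixed point once $R$, $\varphi$ and $d$ are chosen in this order. Then $L'=L''_{\Delta^{-1}f}$ has phase $\tilde\theta$. Its ends satisfy (2.2), as in Lemma 3.2. ∎

### Proof of Proposition 3.3

By the $h$-principle for Legendrian immersions [5, Chapter 16], every trivialization of $TM\otimes\mathbb C$ is induced, up to homotopy, by a Legendrian immersion $M\to\mathbb H$. Multiplying one vector of the trivialization by a circle-valued function, we make its determinant null-homotopic. The phase is then real-valued.

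Whenever $\sup|\theta|>\varphi/2$, apply Lemma 3.4 with $\theta'$ a constant multiple of $\theta$, lowering the supremum by $\varphi/2$. To make the result flat at infinity, first cut off the graph functions of the ends far out. Then bend each plane by $x\mapsto e^{i\vartheta(|x|)}x$. This changes its phase by $n\vartheta+\arctan(|x|\vartheta')$, so a slowly varying $\vartheta$ brings the phase to zero. These modifications increase $\sup|\theta|$ as little as we like.

After finitely many steps $|\theta|\le\varphi/2$. A small generic perturbation makes $L$ embedded, with disjoint asymptotic planes whose projections are transverse. One more application of Lemma 3.4, with $\theta'=0$, gives a model $N$ with $\widehat N\cong M$.

We show that $N(\Pi')$ is embedded for almost every $\Pi'$ near $\Pi$. Let $Z_k(t)$ be the part of the $k$-th new end where $\rho\ge tr$. Fix $T_1(n)$ so that $Z_k(T_1)$ is a graph of small slope. Raising this end has as its Hamiltonian the harmonic function $u_k$ with limit $1$ on this end and $0$ on the others.

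The function $1-u_k$ is positive and decays along $Z_k(T_1)$. Use the barrier $\rho^{-1/2}$, Harnack's inequality on $\partial Z_k(2T_1)$, and the minimum principle outside $Z_k(2T_1)$. They give $T_2(n)>2T_1$ such that
$$u_k(x)>u_k(x')\qquad\text{for }x\in Z_k(T_2),\ x'\notin Z_k(2T_1).\tag{3.4}$$

The complement of all the $Z_k(T_2)$ is embedded. Indeed, it is a small perturbation of a catenoid near each $y_k$, and a graph in a tubular neighborhood of $L$ elsewhere. Hence every double point $(x,x')$ is, after reordering, of the form in (3.4). All this persists for $\Pi'$ near $\Pi$.

Near a double point, choose linear symplectic coordinates in which both sheets are $1$-jet graphs, and let $F$ be the difference of the two functions. By (3.4), $F$ has nonzero derivative in the parameters. Thus $\{F=0\}$ is a smooth hypersurface in the product of the base and the parameter space. The double points are the critical points of its projection to the parameter space. Sard's theorem completes the proof, since generic planes are also disjoint and transverse. ∎

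**Convention 3.5.** Let $\Pi_1,\dots,\Pi_K$ be the planes of $N$. Choose also a Lawlor neck $N_0$ whose planes $\Pi_{K+1},\Pi_{K+2}$ have projections transverse to all the others, and raise it by a large height. Then the following three configurations are embedded: the union of all $K+2$ planes, $N\cup\Pi_{K+1}\cup\Pi_{K+2}$, and $\Pi_1\cup\dots\cup\Pi_K\cup N_0$. This remains true for nearby planes.

## 4. Frameworks of great spheres

### Crossings

We use the circle $g_t=\operatorname{diag}(e^{int},e^{-it},\dots,e^{-it})$ in $\mathrm{SU}(n+1)$, and denote its Hamiltonian by $H$. For odd $n$ it contains $g_\pi=-I$. For $\xi\in\mathbb Z$ put
$$\mathfrak g_\xi=\{h\in\mathfrak g\otimes\mathbb C:\ h\circ g_t=e^{i\xi t}h\}.$$
This space is zero unless $\xi\in\{0,\pm(n+1)\}$.

Suppose the orbit of $p$ is free and $H(p)\ne0$. Darboux's theorem on the quotient gives an *adapted chart* $(\zeta,s)$ on a tube around the orbit, with $s$ circle-valued, in which
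$$H(p)\,\alpha/H=ds+\lambda,\qquad g_t(\zeta,s)=(\zeta,\ s+H(p)t).$$
We center it at $p$, and we require it to identify $(p^\perp,\iota_p\Omega)$ with $(\mathbb C^n,\Omega_0)$ unitarily.

A *crossing* of two spheres $(S,S')$ is a pair $(p,t)$ with $p\in S\cap g_tS'$. We write $p'=g_{-t}p\in S'$. The crossing is *transverse* if $T_pS\cap T_p(g_tS')=0$ and $H(p)\neq0$. Transverse crossings persist under variations $a\in\mathfrak q(S)$ and $a'\in\mathfrak q(S')$, and
$$H(p)\,\dot t=a(p)-a'(p').\tag{4.1}$$
An *edge* is a transverse crossing at which $(T_pS,T_p(g_tS'))$ is a Lawlor pair. We identify edges which differ by $p\mapsto-p$ or, for odd $n$, by $t\mapsto t+\pi$.

The *cluster* consists of $K+2$ spheres through a point $p_*$ whose tangent planes, in an adapted chart, are the directions of $\Pi_1,\dots,\Pi_{K+2}$. By Convention 3.5 we may take $p_*$ and these directions to be generic.

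**Lemma 4.1.** *For almost every cluster, together with almost every finite collection of further spheres, the following hold.*

1. *All crossings are transverse, except self-crossings with $t\in\pi\mathbb Z$. Near $\pi\mathbb Z$ we have $\operatorname{dist}(S,g_tS)\gtrsim\operatorname{dist}(t,\pi\mathbb Z)$, locally uniformly in $S$.*
2. *Let $p$ be $p_*$, or a crossing point of two distinct spheres not both in the cluster. Then $0<|p_0|<1$, and the orbits of $\pm p$ meet the spheres only at the evident points: $\pm p_*$ on the cluster in the first case, and $\pm p\in S$, $\pm p'\in S'$ in the second.*

*Proof.* For two spheres which move independently, transversality follows from Sard's theorem, since $\mathrm{SU}(n+1)$ is transitive on $\mathbb S^{2n+1}$.

For self-crossings, choose an orthonormal basis $f_0,\dots,f_n$ of the span of $S$ such that the first coordinate vector is a unit multiple of $\sqrt\mu f_0+i\sqrt{1-\mu}f_1$. In this basis $\operatorname{Im}g_t$ consists of the block $-\sin t\cdot I_{n-1}$ and a $2\times2$ block with determinant
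$$\sin^2\tfrac{(n-1)t}2-(2\mu-1)^2\sin^2\tfrac{(n+1)t}2 .$$
For generic $\mu$ the zeros outside $\pi\mathbb Z$ are simple, and so give transverse crossings. At points of $\pi\mathbb Z$, the $2\times2$ block is either invertible or zero with invertible derivative. The distance between $S$ and $g_tS$ is comparable to the least singular value of $\operatorname{Im}g_t$, so the estimate follows.

Now consider the cluster. The number $\langle g_tp_*,p_*\rangle$ is real for only finitely many $t$. Hence a generic sphere through $p_*$ meets the orbit of $p_*$ only at $\pm p_*$. At any other crossing $(q,t)$ of two cluster spheres, the intersection $W$ of the spans of $S$ and $g_tS'$ therefore does not contain $p_*$. Vary $S$ by forms $a$ with $a(p_*,\cdot)=0$. The covectors $a(q,\cdot)|_W$ fill out $W^*$, and this is the submersion condition needed for Sard's theorem.

Finally, (1) shows that only finitely many points $p$ of a given sphere have an orbit which meets another given sphere, or which returns to the first at a point other than $\pm p$. A generic sphere misses these orbits. Its crossings also miss $\{z_0=0\}$ and the $z_0$-axis. Fubini's theorem now gives (2). ∎

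### Rigidity and stress

A *framework* is a family of spheres $S_v$ together with edges $e=(v,w,p,t)$. For $a_v\in\mathfrak q(S_v)\otimes\mathbb C$ and $\xi\in\mathbb Z$, put
$$(R_\xi a)_e=e^{i\xi t}a_w(p')-a_v(p).$$
Restrictions of elements of $\mathfrak g_\xi$ lie in $\ker R_\xi$.

An *anchoring* of a sphere $S$ to a family $\mathcal C$ is a finite set of edges between $S$ and members of $\mathcal C$ with two properties. Their endpoints on $S$ are distinct up to sign. The signed evaluations by which $a_S$ enters $R_0$ positively span $\mathfrak q(S)^*$, even after any two are removed. If $S$ is anchored, then
$$|a_S|\lesssim|a_{\mathcal C}|+|R_\xi a|,\tag{4.2}$$
and this stays true if the factors $e^{i\xi t}$ are replaced by arbitrary unit complex numbers. For real $a$, the inequalities $R_0a\ge0$ imply $|a_S|\lesssim|a_{\mathcal C}|$.

Through any point of $S$ with $H\ne0$ there pass spheres forming an edge with $S$, in either order. So every sphere can be anchored to some finite family. Anchorings persist under perturbation and $\mathcal S$ is compact. Hence there is one finite family $\mathcal C$, the *core*, to which every sphere can be anchored. We take it to be generic.

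**Lemma 4.2.** *Consider the infinite framework consisting of the core, a copy of every sphere, and all edges. Every solution of $R_\xi a=0$ is the restriction of an element of $\mathfrak g_\xi$. Every real solution of $R_0a\ge0$ satisfies $R_0a=0$.*

*Proof.* A Lawlor pair $(P,P')$ lies in a closed cycle of $n$ Lawlor pairs, obtained by applying the cyclic permutations of its angles in turn. So in both cases equality holds on the edges with $t=0$.

The special planes at $p$ form a connected space, and nearby planes have a common Lawlor partner. Thus $a_S(p)=F(p)$ is independent of $S$ when $H(p)\ne0$. In the case of inequalities we get $F(g_{-t}p)\ge F(p)$ for all $t$ and all such $p$, so equality holds on all edges. By the anchorings, $a_S$ then depends continuously on $S$. Hence $F$ extends continuously to $\mathbb S^{2n+1}$, and $F\circ g_t=e^{i\xi t}F$.

Each $a_S$ is traceless, so the sum of $F$ over any special unitary basis is zero. Put $\delta(z,\vartheta)=F(e^{i\vartheta}z)-F(z)$. Then $\delta(z,\vartheta)=-\delta(z',-\vartheta)$ whenever $z\perp z'$. Any two unit vectors have a common orthogonal vector, so $\delta$ does not depend on $z$. It is then a continuous homomorphism from the circle to $\mathbb C$, hence zero. Therefore $F$ sums to zero over every unitary basis.

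Gleason's theorem [6] states that a bounded real function on the unit sphere of $\mathbb C^{n+1}$, $n\ge2$, with constant sum over unitary bases is a Hermitian form. We apply it to the real and imaginary parts of $F$. ∎

From now on $\varepsilon=10^{-4}$.

**Proposition 4.3.** *There is a finite connected framework which contains the core and the cluster, satisfies Lemma 4.1, and has the following properties.*

1. *Every sphere outside the core is anchored to it. The cluster spheres have no other edges.*
2. *With the cluster deleted, $|R_\xi a|\gtrsim(1+|\xi|)^{-\varepsilon}\operatorname{dist}(a,\mathfrak g_\xi)$ for all $\xi\in\mathbb Z$.*
3. *The cone of stresses $\{c:\ R_0^{T}c=0,\ c_e>0\text{ for all }e\}$ is nonempty, and no two coordinates $c_e$ are proportional on it.*
4. *There are disjoint sets of edges $\mathcal E_0,\dots,\mathcal E_{99}$ such that, for every $j$ and every $v\in\mathcal C$, evaluation at the endpoints on $S_v$ of the edges of $\mathcal E_j$ is injective on $\mathfrak q(S_v)$.*

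*Proof.* *Large frequencies.* Let $\nu=\dim\mathcal S$. For each $v\in\mathcal C$ choose $\nu$ points $q\in S_v$, with $H(q)\ne0$, whose evaluations form a basis of $\mathfrak q(S_v)^*$. For each $(v,q)$ choose an anchored *test sphere* $S$ which has an additional edge with $S_v$ at $q$. Select $\nu$ of its anchoring edges whose evaluations form a basis of $\mathfrak q(S)^*$ and whose endpoints differ from $\pm q$. Eliminating $a_S$ from these $\nu+1$ rows of $R_\xi$ gives
$$|R_\xi a|\gtrsim|f(S)|,\qquad f(S)=\sum_{i=0}^{\nu}A_i(S,a_{\mathcal C})\,e^{i\xi t_i(S)}.$$
Here the $A_i$ are smooth in $S$ and linear in $a_{\mathcal C}$, and $A_0$ is the value of $a_v$ at the endpoint near $q$. The $t_i$ are the crossing times, with signs. By (4.1) their differentials are distinct. So we can let $S$ range over a small coordinate box on which the derivatives $\partial_1t_i$ are distinct.

Suppose that $|a_{\mathcal C}|=1$, $|a_v(q)|\ge c$, and $|\xi|$ is large. Vandermonde's determinant gives $\max_{j\le\nu}|\xi|^{-j}|\partial_1^jf|\gtrsim1$, while $|\partial_1^jf|\lesssim|\xi|^j$ for every $j$. On each segment of length $c/|\xi|$ in the first coordinate, some derivative of order $j\le\nu$ of $\operatorname{Re}f$ or $\operatorname{Im}f$ is therefore $\gtrsim|\xi|^j$ in absolute value throughout. The usual sublevel estimate shows that $\{|f|\le\delta\}$ has measure $\lesssim\delta^{1/\nu}$.

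Choose $b\ge100$ independent random copies of each test sphere. Cover the unit sphere of the vectors $a_{\mathcal C}$ by $O(\delta^{-J})$ balls of radius $\delta$, where $J=2\nu|\mathcal C|$. The probability that some unit $a_{\mathcal C}$ has $|f|\le\delta$ for all the tests is then $\lesssim\delta^{b/\nu-J}$. Take $\delta=|\xi|^{-\varepsilon}$ and $b$ large. By the Borel–Cantelli lemma and (4.2), almost surely (2) holds outside a finite set $\Xi$ of frequencies. We fix a generic such choice and include $0,\pm(n+1)$ in $\Xi$. The additional edges of the $j$-th copies form $\mathcal E_j$, which gives (4).

*The remaining frequencies.* We claim that there is a finite set of further anchored spheres and edges with the following property. The equations $R_\xi a=0$ for $\xi\in\Xi$, and likewise the real inequalities $R_0a\ge0$, force $a_{\mathcal C}$ to come from $\mathfrak g_\xi$ or $\mathfrak g_0$ respectively.

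Otherwise, for one of these systems, every finite subsystem has a solution with $a_{\mathcal C}$ of unit length and orthogonal to those restrictions. The anchorings bound every $a_S$. Tychonoff's theorem then gives such a solution of the whole infinite system, contradicting Lemma 4.2.

We may enlarge this finite set so that the framework is connected, since nearby spheres have a common neighbor and $\mathcal S$ is connected. The property just obtained is open, because $\mathfrak g_\xi$ always lies in the kernel. Add three generic small perturbations of this set, and anchor the cluster. Then (1) and (2) hold.

By the anchorings, $R_0a\ge0$ now implies $R_0a=0$. Stiemke's lemma, which is linear programming duality, gives a positive stress. Removing any two edges leaves one of the three sets intact and leaves every anchoring spanning. So it does not enlarge $\ker R_0$. Hence the range of $R_0$ contains no nonzero vector supported on two edges, which is the last assertion of (3). ∎

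## 5. Construction of the initial submanifolds

Fix this framework, with $V$ vertices and $E$ edges. Let $m$ be a large odd integer, and put
$$\Lambda=m^{100\varepsilon},\qquad\tau^2=\Lambda/m,\qquad r^2=\eta_0/m .$$
The necks will have size $\tau$ and the models size $r$. The small constant $\eta_0$ is fixed in Proposition 7.3. Constants are now independent of $m$, and $o(\cdot)$ refers to $m\to\infty$.

### The positions of the spheres

Move each cluster sphere by $O(r)$ so that, in the adapted chart at $p_*$ dilated by $1/r$, it converges to $\Pi_i$. Call a transverse crossing *unmarked* unless it is an edge or a crossing of the cluster at $\pm p_*$.

**Lemma 5.1.** *The spheres can be moved by a further $O(1/m)$, preserving this convergence, so that the time of every unmarked crossing has distance $\gtrsim1/m$ from $\frac{2\pi}m\mathbb Z$.*

*Proof.* Move $S_v$ by $a_v/m$, where $a$ lies in a fixed ball and $a_v(p_*)=0$ for the cluster spheres. This preserves the convergence.

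On this space of variations, the functional (4.1) of an unmarked crossing is nonzero. For distinct spheres this holds because evaluations at projectively distinct points are independent. For a self-crossing it holds because $pp^T-p'p'^T$ has rank two, whereas the traceless part of $p_*p_*^T$ has rank $n+1$.

So $mt$ changes by a nonzero linear function of $a$, up to $o(1)$. We need only avoid finitely many periodic families of thin slabs. ∎

From now on $p_e$, $t_e$ and $H_e=H(p_e)$ refer to these positions, and $\kappa_e$ is the flux constant of the Lawlor pair at $e$.

### The heights of the necks

Put $D_e=\lfloor m^\varepsilon\rfloor^j$ for $e\in\mathcal E_j$, and $D_e=0$ for the other edges. Thus $D_e=o(\Lambda)$. Given integers $k_e$, put
$$x_e^+=\frac{2\pi k_e}m,\qquad x_e^-=\frac{2\pi(k_e+D_e)}m,\qquad\eta_e^\pm=H_e\,(x_e^\pm-t_e).$$
In the adapted chart at $p_e$, the sheet $g_{x_e^\pm}S_w$ is $g_{t_e}S_w$ raised by the height $\eta_e^\pm$.

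**Lemma 5.2.** *The $k_e$ can be chosen so that $\eta_e^\pm\approx\tau^2$ and*
$$\kappa_e\big((\eta_e^+)^{n/2}+(\eta_e^-)^{n/2}\big)=\tau^nc_e+o(\tau^{n-2}/m),\tag{5.1}$$
*where $c$ lies in a fixed compact subset of the cone of stresses.*

*Proof.* For $c$ in a fixed ball inside the cone, define $y_e(c)$ by
$$\kappa_e\big(y_e^{n/2}+(y_e+2\pi H_eD_e/\Lambda)^{n/2}\big)=c_e.$$
As $m\to\infty$, the function $y_e$ converges smoothly to a positive multiple of $c_e^{2/n}$.

No nontrivial linear combination of the functions $c_e^{2/n}$ is constant. Indeed, by Proposition 4.3(3), their analytic continuations along a generic line have distinct branch points. So, for every nonzero integer vector $(j_e)$, the mean of $\exp(i\Lambda\sum j_ey_e/H_e)$ over the ball tends to zero.

By Weyl's criterion, the vectors $(\Lambda y_e(c)/H_e)_e$ become equidistributed modulo $2\pi$. We can therefore choose $c$ so that every $mt_e+\Lambda y_e(c)/H_e$ is within $o(1)$ of some $2\pi k_e$. Then $\eta_e^+=\tau^2y_e(c)+o(1/m)$, and (5.1) follows. ∎

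### Patching

Consider special Legendrian sheets in an adapted chart. Suppose they are graphs, over the asymptotic planes of a model dilated by $\delta$, of functions whose $j$-th derivatives are $O(|\zeta|^{3-j})$ for $|\zeta|\ge\delta$. We replace them by the dilated model in $|\zeta|\le\delta^{3/4}$, and interpolate the graph functions on $\delta^{3/4}\le|\zeta|\le2\delta^{3/4}$. We call the result a *patch of size $\delta$*.

On the sheets joined by a patch we take a smooth scale function $\rho\approx\delta+|\zeta|$. Elsewhere $\rho\approx1$. The spherical and flat phases differ by $O(\rho)$. The cutoff contributes $O(\delta^{3/4}+\delta^{n/4})$. Hence on a patch
$$|\theta|_{0,x}\lesssim\delta^{3/4},\qquad\operatorname{supp}\theta\subset\{\rho\lesssim\delta^{3/4}\}.\tag{5.2}$$

**Definition 5.3.** The initial submanifold $\Sigma_1$ is obtained from the $mV$ spheres $g_tS_v$, $t\in\frac{2\pi}m\mathbb Z$, as follows. For each edge and each sign, join $S_v$ to $g_{x_e^\pm}S_w$ near $\pm p_e$ by a patch of size $\tau$, using the Lawlor neck of height $\eta_e^\pm$. At $-p_e$ we use the antipodal image of the chart at $p_e$. Then extend by the action of $\mathbb Z_m$.

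The framework is connected, and a pair of necks with $D_e=1$ connects consecutive copies of a sphere. So $\Sigma_1$ is connected.

### Stiffness

Let $\mathfrak Q$ be the $\ell^2$ sum of the spaces $\mathfrak q$ of the $mV$ spheres. Restriction embeds $\mathfrak g$ in $\mathfrak Q$, with $\|h\|^2\approx m|h|^2$; this follows from the anchorings applied to each $\mathfrak g_\xi$. For $a\in\mathfrak Q$, let $\mathbf Ra$ assign to each neck the value of $a$ at its endpoint on the second sphere minus the value on the first.

**Lemma 5.4.** *If $a\perp\mathfrak g$, then $\|\mathbf Ra\|\gtrsim m^{-3\varepsilon}\|a\|$. If $a$ is also $\mathbb Z_m$-invariant, then $\|\mathbf Ra\|\gtrsim\|a\|$.*

*Proof.* Decompose into characters $\xi$ of $\mathbb Z_m$, with $|\xi|<m/2$. Each edge contributes the two rows
$$e^{i\xi x_e^\pm}a_w(p'_e)-a_v(p_e).$$
For $\xi\in\{0,\pm(n+1)\}$ these converge to the rows of $R_\xi$, whose kernel is $\mathfrak g_\xi$. This gives a uniform bound. For the other $\xi$ it suffices, by (4.2), to bound $a_{\mathcal C}$.

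Suppose $|\xi|\le m^{1-102\varepsilon}$. The rows not involving the cluster differ from those of $R_\xi$ by $O(|\xi|\tau^2)=O(m^{-2\varepsilon})$. So Proposition 4.3(2) applies.

Suppose instead $m^{-102\varepsilon}\le|\xi|/m\le\frac12$. Take the largest $j\le99$ with $\lfloor m^\varepsilon\rfloor^j|\xi|/m\le\frac12$. Then $|1-e^{2\pi i\xi D_e/m}|\gtrsim m^{-3\varepsilon}$ for $e\in\mathcal E_j$. Subtracting the two rows of $e$ bounds $a_w(p_e')$, and hence also $a_v(p_e)$, by $Cm^{3\varepsilon}$ times these rows. Proposition 4.3(4) completes the proof. ∎

## 6. The linearized equation

We treat two submanifolds $\Sigma$ at once. The first is $\Sigma_1$. The second, $\Sigma_2$, is obtained by perturbing $\Sigma_1$ by a function of size $o(1/m)$ in all scaled norms, and then adding a bounded number of patches of size $r$ at copies of the cluster. It is specified in Proposition 7.2.

### Norms and forces

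Cut $\Sigma$ along the waists of the necks of size $\tau$, and along a fixed sphere in each end of each model. This gives one cell $D_v$ for each of the $mV$ spheres; from now on $v$ indexes these. The compact part of a model is assigned to one of its adjacent cells.

Put $w=(\delta/\rho)^{1/2}+\rho^{1/2}$ near a patch of size $\delta$, and $w\approx1$ elsewhere. Define
$$\|u\|_v=\sup_{D_v}|u|_{2,x},\qquad\|f\|'_v=\sup_{D_v}\rho^2w^{-1}|f|_{0,x}.$$
We write $\|u\|$ and $\|f\|'$ for the $\ell^2$ norms over $v$, and $\|u\|_\infty=\max_v\|u\|_v$. By (5.2), a patch of size $\delta$ contributes $O(\delta^{17/8})$ to $\|\theta\|_v'$.

Choose invariantly a nonzero cutoff function $\chi_v\ge0$ in each cell, supported away from the necks and the cluster points. Give $\mathfrak q(S_v)$ the inner product $\int\chi_vab$. Let $a(u)\in\mathfrak Q$ be the corresponding projection of a function $u$, and let $\pi$ be the orthogonal projection of $\mathfrak Q$ onto $\mathfrak g^\perp$.

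Extend each $b\in\mathfrak q(S_v)$ sesquilinearly to an element of $\mathfrak g$. Define the force $\Phi(u)\in\mathfrak Q$ by
$$\langle\Phi_v(u),b\rangle=\int_{\partial D_v}\beta_b,$$
with the integral taken on the perturbed immersion $\Sigma_u$.

On a patch of size $\delta$ centered at $p$, the pullback of $\delta^{-n}d\beta_b$ by the dilation is $b(p)\operatorname{Im}\Omega_0+O(\delta|b|)$ on compact sets, with all derivatives. By Stokes' theorem, each boundary sphere therefore contributes $\delta^n$ times a uniformly smooth function of $\delta^{-2}u$. For a Lawlor neck this contribution is $\pm b(p)$ times the flux, up to $O(\tau^{n+1}|b|)$. Since $R_0^Tc=0$ and the spheres have moved by $O(r)$, (5.1) gives
$$\tau^{2-n}|\Phi_v(0)|=o(1/m)\qquad\text{on }\Sigma_1.\tag{6.1}$$

For $u$ with $a(u)\perp\mathfrak g$ and for $\mu\in\mathfrak Q$, put
$$\mathcal T(u,\mu)=\Big(\theta_u-\sum\chi_v\mu_v,\ \ \tau^{2-n}\pi\Phi(u)\Big).$$
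Let $\mathcal N$ be the part of $\mathcal T$ of order at least two, and let $\delta$ be the smallest patch size. By the preceding remarks and (A.1), if $\|u\|_\infty$ and $\|u'\|_\infty$ are at most $c\delta^2$, then
$$\|\mathcal N(u)-\mathcal N(u')\|\lesssim\delta^{-2}\big(\|u\|_\infty+\|u'\|_\infty\big)\|u-u'\|.\tag{6.2}$$

**Lemma 6.1.** *If $\mathcal T(u,\mu)=0$ and $\|u\|_\infty+\max|\mu_v|=o(1/m)$, then $\Sigma_u$ is special Legendrian.*

*Proof.* We have $\Phi(u)=h$ for some $h\in\mathfrak g$. Formula (2.1) on $D_v$ gives $\mu_v=h|_{S_v}+o(|h|)$. Formula (2.1) on the closed manifold then gives
$$0=\int h\sin\theta_u=\|h\|^2+o(m|h|^2).$$
Hence $h=0$ and $\mu=0$. ∎

### Solving the linearized equation

**Proposition 6.2.** *The derivative of $\mathcal T$ at $0$ is an isomorphism, and its inverse has norm $\lesssim m^{6\varepsilon}$. On $\Sigma_1$, for invariant data, the inverse has norm $\lesssim1$.*

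*Proof.* *Step 1.* We first show that
$$\mathcal Lu-\sum\chi_v\mu_v=f,\quad a(u)=0\qquad\Longrightarrow\qquad\|u\|+\|\mu\|\lesssim\|f\|'.\tag{6.3}$$

Consider the region $\{\rho\le\rho_0\}$ around a patch, with $\rho_0$ small and fixed. On the undilated model, let $W_0$ be the decaying solution of $\Delta W_0=-(1+|\zeta|^2)^{-5/4}$. It is positive and $O((1+|\zeta|)^{-1/2})$. Transplant it to the region and put $W=1+W_0-\rho^{1/2}$. The metric differs from that of the dilated model by $O(\rho_0)+o(1)$ in scaled norms. So $W\approx1$ and $\mathcal LW\le-c\rho^{-2}w$. The maximum principle for $u/W$ gives
$$\sup_{\rho\le\rho_0}|u|\lesssim\sup_{\rho=\rho_0}|u|+\max\|f\|'_v,\tag{6.4}$$
with the maximum taken over the adjacent cells.

Next, for every $\epsilon>0$ there is $C_\epsilon$ such that, for large $m$,
$$\sup_{D_v\cap\{\rho\ge\rho_0\}}|u|+|\mu_v|\le C_\epsilon\|f\|_v'+\epsilon\sup_{D_v}|u|.\tag{6.5}$$
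If not, normalize the left side to be $1$ and pass to a limit. We obtain a nonzero pair $(u,\mu)$ on a sphere minus finitely many points, with $u$ bounded and $\mathcal Lu=\chi\mu$. The singularities are removable. Pairing with $\mu$ gives $\mu=0$. Then $u\in\mathfrak q$, and $a(u)=0$ gives $u=0$, a contradiction.

Each cell meets a bounded number of patches. Summing the squares of (6.4) and (6.5), with $\epsilon$ small, and applying the Schauder estimates proves (6.3).

*Step 2.* For $a\in\mathfrak Q$ define a function $\tilde a$ as follows. It equals $a_v$ on the $v$-th sphere. On a patch it is the bounded harmonic function of the model whose limits are the values of the adjacent $a_v$ at the center. We interpolate where $\rho\approx\delta^{3/4}$.

The computation behind (5.2) shows that a patch contributes $O(\delta^{1/8})$ to $\|\mathcal L\tilde a\|'_v$, relative to the adjacent $|a_v|$. On $\Sigma_2$ the preliminary perturbation contributes $O(\Lambda^{-1})$. The models contribute $O((r/\tau)^{n-2})$ to $\tau^{2-n}d\Phi$. All these quantities are $O(\Lambda^{-1/2})$. Using (2.4), we obtain
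$$\|\mathcal L\tilde a\|'\lesssim\Lambda^{-1/2}\|a\|,\qquad\big\|\tau^{2-n}d\Phi(\tilde a)+\mathbf R^T\mathbf C\mathbf Ra\big\|\lesssim\Lambda^{-1/2}\|a\|.\tag{6.6}$$
Here $\mathbf C$ is diagonal, with entries $\frac n2\kappa_e(\eta_e^\pm/\tau^2)^{n/2-1}\approx1$.

*Step 3.* Suppose $d\mathcal T(u,\mu)=(f,\phi)$, and write $u=\tilde a+u'$ with $a=a(u)$. By (6.3) and (6.6),
$$\|u'\|+\|\mu\|\lesssim\|f\|'+\Lambda^{-1/2}\|a\|.$$
Also $\tau^{2-n}\|d\Phi(u')\|\lesssim\|u'\|$. Pairing the second component of the equation with $a$ therefore gives
$$\|\mathbf Ra\|^2\lesssim\|a\|\big(\|\phi\|+\|f\|'\big)+\Lambda^{-1/2}\|a\|^2 .$$
Since $\Lambda^{-1/2}=m^{-50\varepsilon}$, Lemma 5.4 absorbs the last term and gives both bounds. The operator has index zero, so it is an isomorphism. ∎

## 7. The main results

### The symmetric solution

**Proposition 7.1.** *There is an invariant function $u_1$ with $\|u_1\|_\infty=o(1/m)$ such that $B=(\Sigma_1)_{u_1}$ is special Legendrian.*

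*Proof.* On invariant data the $\ell^2$ norms are comparable to $\sqrt m$ times the supremum norms, so we may use the latter. We have $\tau^{17/8}=o(1/m)$. Together with (6.1), this gives $\mathcal T(0)=o(1/m)$. The inverse of the derivative is bounded, and $\tau^{-2}/m\to0$. By (6.2), the contraction principle gives a zero of $\mathcal T$ of size $o(1/m)$. Lemma 6.1 applies. ∎

### Inserting the model

Since $\|u_1\|_\infty=o(r^2)$, the cluster sheets of $B$ at $p_*$ still converge to $\Pi_1,\dots,\Pi_{K+2}$ after dilation by $1/r$. They are uniformly smooth at unit scale. Choose an affine special Legendrian plane $\Pi_i'$ through a point of the $i$-th dilated sheet at bounded distance from the origin, with direction within $O(r)$ of the tangent plane there. Then $\Pi'\to\Pi$, and the sheets satisfy the hypothesis for patching with the models $N(\Pi')$ and $N_0(\Pi')$ of Lemma 3.2.

Fix $j$ with $0\le j<2(2E-V)$.

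**Proposition 7.2.** *Let $\Sigma_2$ be obtained from $B$ by patching in $N(\Pi')$ at $p_*$, and $N_0(\Pi')$ at $j$ other points of the $\mathbb Z_m$-orbit of $p_*$, all with size $r$. There is $u_2$ with $\|u_2\|\lesssim m^{-44\varepsilon}r^2$ such that $\Sigma=(\Sigma_2)_{u_2}$ is special Legendrian.*

*Proof.* On $B$ the phase vanishes, and by (2.1) so do all the forces. On $\Sigma_2$ the error is therefore supported in a bounded number of cells, and
$$\|\mathcal T(0)\|\lesssim r^{17/8}+\tau^{2-n}r^n\lesssim m^{-50\varepsilon}r^2.$$
On the ball of radius $Cm^{-44\varepsilon}r^2$, Proposition 6.2 and (6.2) give a contraction with constant $O(m^{-38\varepsilon})$. Lemma 6.1 applies to its fixed point. ∎

### Embeddedness

**Proposition 7.3.** *If $\eta_0$ is small and $m$ is large, then $\Sigma$ is embedded.*

*Proof.* By Lemma 4.1(2) there are fixed disjoint tubes around the orbits of the points $\pm p_e$ and $\pm p_*$ which contain only the evident sheets. We consider three regions, taken with a little overlap.

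*Outside the tubes.* By Lemmas 4.1(1) and 5.1, distinct spheres among the $mV$ are at distance $\gtrsim1/m$ from each other here. For self-crossings near $t=\pi$ we use that $m$ is odd. The total displacement is $o(1/m)$ in $C^1$, so there is no double point.

*The tubes of an edge.* Let $Y^\pm$ be the projections of the two patched necks to the $\zeta$-ball. Each is an embedded Lagrangian with a tubular neighborhood of radius $\approx\rho$. The components of $\Sigma$ coming from $Y^+$ are $1$-jet graphs over it of the functions
$$2\pi H_e\,l/m+o(1/m),\qquad l\in\mathbb Z_m,$$
with the error measured in the scaled $C^1$ norm. They are thus disjoint. The same holds for $Y^-$.

For even $n$ the two families lie in different tubes, and we are done. For odd $n$ they lie in the same tube, offset by $g_\pi$. The second family then consists of the graphs over $Y^+$ of
$$\frac{2\pi H_e}m\Big(l+\frac12+D_ef\Big)+o(1/m).$$
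Here $(\eta_e^--\eta_e^+)f$ is the graph function of one patched neck over the other. If $D_e=0$ the two families are clearly disjoint. Otherwise, since $\eta_e^-/\eta_e^+\to1$, (2.3) gives
$$\operatorname{dist}(f,\{0,1\})\lesssim(\tau/\rho)^{n-2}\ \text{ everywhere},\qquad\rho|\nabla f|\gtrsim(\tau/\rho)^{n-2}\ \text{ where }\rho\le c\tau^{3/4}.$$
At a common point of the two families the values agree, which forces $D_e(\tau/\rho)^{n-2}\gtrsim1$. As $D_e\le\Lambda$, this implies $\rho=o(\tau^{3/4})$. The gradients then differ by $\gtrsim1/(m\rho)$, a contradiction.

*The tubes of the cluster.* Here $\Sigma$ consists of layers, one near each point $g_t(\pm p_*)$ with $t\in\frac{2\pi}m\mathbb Z$. The heights of these points within one tube differ by at least $\pi|H(p_*)|/m$.

After dilation by $1/r$, each layer converges to one of the three embedded configurations of Convention 3.5. For a fixed large $R$, its part outside $|\zeta|\le Rr$ consists of graphs, with functions $O(r^2)$, over $K+2$ sheets. The projections of these sheets are separated by $\gtrsim|\zeta|$ and are the same for all the layers. So each layer is embedded.

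Two different layers could meet only over the same sheet or over $|\zeta|\le2Rr$. In both cases their heights differ from those of the unperturbed positions by at most $Cr^2+o(1/m)$, where $C$ depends only on the models. Choosing $2C\eta_0<\pi|H(p_*)|$ makes the layers disjoint. ∎

### The main theorem

*Proof of Theorem A.* Assume (1). The manifold $B$ is an oriented connected sum of standard spheres along a connected graph with $mV$ vertices and $2mE$ edges. All the gluings use Euclidean coordinates on the ends. So $B$ is the connected sum of $m(2E-V)+1$ copies of $S^1\times S^{n-1}$.

Inserting $N$ adds the summand $M$ and $K-1$ handles. Each copy of $N_0$ adds one handle. Hence the embedded special Legendrian $\Sigma$ is diffeomorphic to $M\#k(S^1\times S^{n-1})$, where
$$k=m(2E-V)+K+j.$$
As $m$ ranges over the large odd integers and $0\le j<2(2E-V)$, this takes every large value. Thus (3) holds, and (3) implies (2).

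Assume (2), and let $\Sigma$ be the link. Its cone is Lagrangian, so $(T\Sigma\oplus\mathbb R)\otimes\mathbb C$ is trivial. Hence $TM\otimes\mathbb C$ is stably trivial away from a point, and its class comes from $\widetilde K(S^n)$. This group vanishes for odd $n$. For even $n$ it is detected by $\int_M\operatorname{ch}(TM\otimes\mathbb C)$. This Pontryagin number is zero, because $M$ is cobordant to $\Sigma$. Finally, a stably trivial complex bundle of rank $n$ over an $n$-manifold is trivial. ∎

*Proof of Corollary B.* Orientable $3$-manifolds are parallelizable, and homotopy spheres are stably parallelizable. On a closed oriented $4$-manifold, $TM\otimes\mathbb C$ has trivial determinant and is classified by $c_2=-p_1$, which is $-3$ times the signature. For $n\ge4$, every finitely presented group is the fundamental group of a closed hypersurface in $\mathbb R^{n+1}$, namely the boundary of a regular neighborhood of a presentation complex. ∎

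## Appendix A. Perturbation of Legendrian immersions

Let $x:\Sigma\to\mathbb S^{2n+1}$ be a Legendrian immersion with second fundamental form $A$, and put $C(X,Y,W)=\langle A(X,Y),iW\rangle$. Consider the map
$$T\Sigma\times\mathbb R\to\mathbb S^{2n+1},\qquad(v,u)\mapsto e^{2iu}\,\frac{x+iv}{\sqrt{1+|v|^2}}.$$
A direct computation shows that it pulls $\alpha$ back to $du-p$, where
$$p=\frac{\langle v,\cdot\rangle-\frac12C(v,v,\cdot)}{1+|v|^2}.$$
For small $v$ the map $v\mapsto p$ is invertible. Given a function $u$ with small differential, solving $p=du$ therefore defines a Legendrian immersion $\Sigma_u$. Its first variation is normal and has Hamiltonian $u$.

In $\mathbb H$ we use instead the map $(v,u)\mapsto(\zeta+iv,\ s+u-\lambda_\zeta(iv))$, for which $p=\langle v,\cdot\rangle-\frac12C(v,v,\cdot)$.

Suppose that $|\nabla\rho|\lesssim1$ and $\rho^{j+1}|\nabla^jA|\lesssim1$ for each $j$, with $\rho\lesssim1$ in the spherical case. The phase $\theta_u$ of $\Sigma_u$ depends on the value of $u$ only through the term $2(n+1)u$, which is absent in $\mathbb H$. Otherwise it is a uniformly smooth function of $\rho^{-1}du$ and $\nabla du$. Hence, when $[u]$ and $[u']$ are small,
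$$\theta_u=\theta+\mathcal Lu+Q(u),\qquad|Q(u)-Q(u')|_{0,x}\lesssim\big([u]+[u']\big)\,[u-u'].\tag{A.1}$$
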